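\documentclass[reqno,fleqn]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\zoo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PH}{\mathsf{PH}}
\newcommand{\PHcc}{\mathsf{PH}^{\mathrm{cc}}}
\newcommand{\BQPcc}{\mathsf{BQP}^{\mathrm{cc}}}
\newcommand{\GHD}{\operatorname{GHD}}
\newcommand{\HB}{\operatorname{HB}}
\newcommand{\MOD}{\operatorname{MOD}}
\DeclareMathOperator{\prank}{prank}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\Exp}{\mathbf E}
\DeclareMathOperator*{\Prob}{\mathbf P}

\title{Quantum Sampling and the Communication Polynomial Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

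\begin{abstract}
The \emph{communication polynomial hierarchy} consists of the two-party
problems solved by constant-depth circuits of quasipolynomial size whose inputs
are combinatorial rectangles. We prove that it cannot simulate quantum
communication for search and sampling problems. We exhibit a total relation on
$O(n)$-bit inputs that is solved by simultaneous quantum messages of
$O(\log n)$ qubits, without entanglement, but requires size
$\exp(\tilde\Omega(n^{1/(2d)}))$ at depth $d$. The exponent is optimal up to
a change of two in the depth. The lower bound holds for randomized circuits,
uniformly random inputs, and any constant success probability.

We also determine the cost of gap Hamming distance at depth $d$ to be
$\tilde\Theta(n^{1/(2d)})$. In particular, its Arthur--Merlin communication
complexity is $\tilde\Theta(\sqrt n)$. Our lower bounds use, as a black box,
the recent rigidity theorem for the Walsh--Hadamard matrix.
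\end{abstract}

\maketitle

\section{Introduction}

A \emph{rectangle circuit} is a Boolean circuit with gates of unbounded fan-in,
each of whose inputs tests whether $x\in A$ and $y\in B$ for arbitrary sets
$A,B$. Here $x$ is Alice's input and $y$ is Bob's. A \emph{depth-$d$ protocol of
cost $c$} is a probability distribution on rectangle circuits of depth at most
$d$ and size at most $2^c$. Depth one already contains randomized,
nondeterministic, and Arthur--Merlin communication. Constant depth and
polylogarithmic cost give the randomized form of the communication polynomial
hierarchy $\PHcc$ of Babai, Frankl, and Simon~\cite{bfs}. See~\cite{gpw} for a
survey of the classes involved.

For forty years, no explicit problem was known to lie outside $\PHcc$. Cao, Qi,
and Wang~\cite{cqw} and Kominers and Thaler~\cite{kt} recently showed that inner
product modulo two is such a problem. Both derive the result from the rigidity
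of the Walsh--Hadamard matrix, which they obtain from work of OpenAI on the
asymptotic spectrum of tensors~\cite{openai}. Wunderlich~\cite{wunderlich}
extended the separation to randomized $\mathsf{PP}$ protocols. These results do
not compare the hierarchy with quantum communication, because inner product is
hard for quantum protocols as well~\cite{cdnt}. This paper makes that comparison
for search and sampling problems.

\subsection*{Quantum communication and the hierarchy}
Exponential savings of quantum over \emph{randomized} communication are well
established. Raz~\cite{raz} obtained them for a promise problem, and Klartag and
Regev~\cite{kr} showed that one quantum message suffices. Montanaro~\cite{montanaro}
proved a linear lower bound for distributed Fourier sampling, and Anselm et
al.~\cite{adgg} gave an optimal separation for a relation. Gavinsky~\cite{gavinsky20}
showed that for relations, even simultaneous quantum messages without
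entanglement can outperform classical interaction. He recently separated
quantum from Merlin--Arthur communication with a total function~\cite{gavinsky26}.
To our knowledge, no superpolylogarithmic lower bound was known for a
quantum-easy problem of any kind against Arthur--Merlin protocols, let alone
against the higher levels of the hierarchy.

The situation in query complexity is different. There, Aaronson~\cite{aaronson}
separated quantum computation from the polynomial hierarchy for search and
sampling, and Raz and Tal~\cite{rt} later did so for decision problems. Both
proofs rest on lower bounds for circuits that read individual input bits. These
lower bounds do not survive arbitrary preprocessing of $x$ and $y$.

Our problem is a variant of the gap Hamming relation of~\cite{gavinsky20}. Let
$n=2^m$, and index the coordinates of $x,y\in\{-1,1\}^n$ by $\F_2^m$. For
$\tau=(a,s)\in\F_2^m\times\F_2^m$, define
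\[
\Phi_\tau(x,y)=\frac1{\sqrt n}\sum_{i\in\F_2^m}(-1)^{\langle s,i\rangle}x_i\,y_{i+a}.
\]
Suppose that Alice and Bob send their inputs to a referee as $m$-qubit phase
states, and that the referee measures in the Bell basis. The outcome $\tau$ has
the \emph{Bell distribution}
\[
B_{x,y}(\tau)=\Phi_\tau(x,y)^2/n^2 .
\]
In the \emph{heavy Bell outcomes} problem $\HB_{n,k}$, the players hold $k$
pairs $(x^1,y^1),\dots,(x^k,y^k)$. They must output $\tau_1,\dots,\tau_k$ such
that $|\Phi_{\tau_j}(x^j,y^j)|\geq1/2$ for at least $0.7k$ indices $j$. Every
input has a valid output.

\begin{thm}\label{thm:search}
Fix an integer $d\geq1$ and a constant $0<\eps<1$. Let $n$ be a power of two,
and let $k\geq400/\eps$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\HB_{n,k}$ has a quantum simultaneous-message protocol with $2k\log n$
qubits, no entanglement or shared randomness, and error at most $e^{-k/200}$ on
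every input.
\item Every depth-$d$ protocol that solves $\HB_{n,k}$ with probability at least
$\eps$ on a uniformly random input has cost $\tilde\Omega(n^{1/(2d)})$.
\item If $k\leq n$, then $\HB_{n,k}$ has a depth-$(d+2)$ protocol with cost
$\tilde O(n^{1/(2d)})$ and error $o(1)$ on every input.
\end{enumerate}
\end{thm}

\noindent
For constant $k$, this is an exponential separation between simultaneous quantum
messages and every level of the hierarchy, for a relation with $O(\log n)$
output bits. Our lower bounds continue to hold when the circuits have $\MOD_p$
gates for a fixed odd prime $p$. For the sampling problem, we determine the best
achievable accuracy.

\begin{thm}\label{thm:sampling}
Fix an integer $d\geq1$ and a constant $\eps>0$. Suppose that the output
distribution of a depth-$d$ protocol is within statistical distance
$\sqrt{2/(\pi e)}-\eps$ of $B_{x,y}$, on average over uniformly random $x,y$.
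Then the protocol has cost $\tilde\Omega(n^{1/(2d)})$.
\end{thm}

\noindent
The constant $\sqrt{2/(\pi e)}=0.483\ldots$ is optimal. It is attained in the
limit by ignoring the input and outputting a uniformly random $\tau$. As an
application of Theorem~\ref{thm:search}, we show that Aaronson's relational
oracle separation holds relative to an \emph{algebraic} oracle in the sense
of~\cite{aw}; see Corollary~\ref{cor:oracle}. We do not settle the decision
version of the question, which is whether $\BQPcc\subseteq\PHcc$ for promise
problems.

\subsection*{Gap Hamming distance}
In the problem $\GHD_n$, the players hold $x,y\in\{-1,1\}^n$ and must
distinguish $\sum_i x_iy_i\geq\sqrt n$ from $\sum_i x_iy_i\leq-\sqrt n$. Its
randomized complexity is $\Theta(n)$~\cite{cr}, and Gur and Raz~\cite{gr} proved
an $\Omega(\sqrt n)$ lower bound for Merlin--Arthur protocols. The same argument
that proves Theorem~\ref{thm:search} settles its complexity at every depth.

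\begin{thm}\label{thm:ghd}
Fix an integer $d\geq1$. The least cost of a depth-$d$ protocol for $\GHD_n$
with error $1/3$ is $\tilde\Omega(n^{1/(2d)})$ and $O(n^{1/(2d)})$. In
particular, $\GHD_n$ has Arthur--Merlin communication complexity
$\tilde\Theta(\sqrt n)$.
\end{thm}

\noindent
Kominers and Thaler~\cite{kt} proved an $\Omega(\sqrt n)$ Arthur--Merlin lower
bound for inner product. The usual reduction to gap Hamming distance squares the
input length, and so transfers this bound only as $\Omega(n^{1/4})$.

\subsection*{Our approach}
All three lower bounds come from one statement, Theorem~\ref{thm:core}. It says
that the normalized inner product of two random sign vectors remains nearly
Gaussian after conditioning on any event of inverse-polynomial probability and
low probabilistic rank. It is essential that the event may be rare. We apply the
theorem to the event that a protocol outputs a particular $\tau$, which typically
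has probability about $n^{-2}$.

To prove the theorem, we show that an event which distorts the inner product
also detects a bias of at most $1/\sqrt n$ in the products $x_iy_i$. With such a
test, the players can locate the intersection size of two subsets of
$\{1,\dots,N\}$ to within $O(N/\sqrt n)$. Parity has low rank on an interval of
this length, and for $N\approx n/\log^2n$ this contradicts rigidity.

Several ingredients have precedents. Amplifying one rare output of a sampler by
approximate counting is the idea of Aaronson~\cite{aaronson}; see
also~\cite{ac}. Turning a distinguisher for a small bias into a circuit that
counts goes back to Shaltiel and Viola~\cite{sv}. Interpolation of parity on an
interval is used by Alman and Williams~\cite{alw}. Our upper bounds adapt the
formulas of O'Donnell and Wimmer~\cite{ow} and Amano~\cite{amano} for
approximate majority. The only recent result that our proofs assume is the
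rigidity theorem, stated as Theorem~\ref{thm:rigidity}.

\section{Preliminaries}

We write $\log$ for the logarithm to base $2$, and $\tilde O,\tilde\Omega$ hide
powers of $\log n$. We fix an odd prime $p$ once and for all, and all ranks are
over $\F_p$. Implied constants may depend on $p$, $d$, and $\eps$, and $n$ is
always assumed sufficiently large in terms of these. The entrywise product of
matrices is denoted by $A\circ B$.

Let $X=\{-1,1\}^n$, and for $x,y\in X$ put
\[
\Phi(x,y)=\frac1{\sqrt n}\sum_{i}x_iy_i .
\]
For $-1\leq\rho\leq1$, let $\mu_\rho$ be the distribution on $X\times X$ with
density $\prod_i(1+\rho x_iy_i)$ relative to the uniform distribution. Under
$\mu_\rho$, the pairs $(x_i,y_i)$ are independent, each $x_i$ is uniform, and
$x_iy_i$ has mean $\rho$ and is independent of $x_i$. Probabilities and
expectations over $X\times X$ are uniform unless another distribution is
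indicated.

\subsection{Protocols}
Our circuits have AND, OR, and $\MOD_p$ gates of unbounded fan-in. Any wire or
output may be negated for free, and there may be several outputs. The
\emph{size} is the number of gates and inputs. The \emph{depth} is the largest
number of gates on a path. Rectangle circuits and depth-$d$ protocols are as in
the introduction. None of our upper bounds uses $\MOD_p$ gates. An
\emph{Arthur--Merlin protocol} of cost $c$ is a distribution on unions of at most
$2^c$ rectangles~\cite{gpw}.

\subsection{Probabilistic rank}
The \emph{$\delta$-error probabilistic rank} of a matrix $F$, denoted
$\prank_\delta F$, is the least $R\geq1$ for which some random matrix $L$ of rank
at most $R$ satisfies $\Prob[L(x,y)\neq F(x,y)]\leq\delta$ at every entry. This
quantity does not increase if rows and columns are permuted, deleted, or
repeated. The next proposition is the matrix form of the method of
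Razborov~\cite{razborov} and Smolensky~\cite{smolensky}.

\begin{prop}\label{prop:circuit}
Let $C$ be a single-output circuit of constant depth $d\geq1$ and size at most
$S$, where $S\geq2$. Let $F_1,\dots,F_Q$ be Boolean matrices of the same shape,
one for each input of $C$, with $\prank_\delta F_i\leq R$. Then for
$0<\eta\leq1/2$, the entrywise composition satisfies
\[
\log\prank_{Q\delta+\eta}C(F_1,\dots,F_Q)
=O\left(\log(SR)\,\log^{d-1}\frac S\eta\,\log\frac1\eta\right).
\]
\end{prop}

\begin{proof}
A $\MOD_p$ gate is a polynomial of degree $p-1$ over $\F_p$. For uniformly random
$c_{ij}\in\F_p$, the OR of bits $z_i$ equals
\[
1-\prod_{j=1}^{\ell}\Bigl(1-\Bigl(\sum_ic_{ij}z_i\Bigr)^{p-1}\Bigr)
\]
except with probability $p^{-\ell}$. An AND gate is handled by negation. Take
$\ell=\lceil\log(2/\eta)\rceil$ at the output gate and
$\ell=\lceil\log(2S/\eta)\rceil$ elsewhere. This gives a random polynomial of
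degree $D=O(\log^{d-1}(S/\eta)\log(1/\eta))$ that computes $C$ on each input with
error at most $\eta$.

Now substitute for each $F_i$ its random approximant, written as a sum of $R$
matrices of rank at most one. The result errs at each entry with probability at
most $Q\delta+\eta$. It is a linear combination of at most $(QR+1)^D$ entrywise
monomials, each of rank at most one.
\end{proof}

\begin{cor}\label{cor:outputs}
Let a Boolean matrix $F$ be an arbitrary function of at most $4\log n$ outputs of
a rectangle circuit of depth $d$ and size at most $2^c$. Then
\[
\log\prank_{n^{-6}}F=O\bigl((c+\log n)^d\log^2n\bigr).
\]
\end{cor}

\begin{proof}
By Proposition~\ref{prop:circuit} with $\delta=0$ and $R=1$, each output has
$n^{-7}$-error probabilistic rank at most $R'$, where
$\log R'=O((c+\log n)^d\log n)$. The matrix $F$ is a polynomial of degree at most
$4\log n$ in these outputs. Substituting the approximants gives rank at most
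$(1+4R'\log n)^{4\log n}$ and error at most $4n^{-7}\log n\leq n^{-6}$.
\end{proof}

\subsection{Inner product modulo two}
For $u,v\in\zoo^N$, let $W(u,v)=\sum_iu_iv_i$, computed over the integers. The
\emph{Walsh--Hadamard matrix} is $H_N=[(-1)^{W(u,v)}]_{u,v}$. We use the
following theorem of Cao, Qi, and Wang~\cite{cqw}, which they prove over every
field of characteristic other than two. See also~\cite{kt}. These are recent
preprints that build on~\cite{openai}, and we do not reprove the result.

\begin{thm}[Cao, Qi, and Wang]\label{thm:rigidity}
There is a constant $\gamma>0$ such that for all sufficiently large $N$, every
$2^N\times2^N$ matrix over $\F_p$ of rank at most $2^{\sqrt N}$ differs from $H_N$
in at least $\gamma4^N$ entries.
\end{thm}

\noindent
By contrast, $H_N$ has low rank once $W$ is known approximately;
cf.~\cite{alw}.

\begin{prop}\label{prop:window}
For all integers $w$ and $\Delta\geq1$, there is a matrix $P_w$ of rank at most
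$(N+1)^{2\Delta}$ that agrees with $H_N$ wherever $|W-w|\leq\Delta$.
\end{prop}

\begin{proof}
Put $w_0=w-\Delta$ and
\[
P_w=(-1)^{w_0}\sum_{j=0}^{2\Delta}(-2)^j\binom{W-w_0}{j}.
\]
If $0\leq W-w_0\leq2\Delta$, the sum equals $(1-2)^{W-w_0}$, so that
$P_w=(-1)^W$. By Vandermonde's identity, $P_w$ is an integer linear combination of
the functions
\[
\binom W\ell=\sum_{|T|=\ell}\;\prod_{i\in T}u_iv_i,\qquad \ell\leq2\Delta .
\]
It is therefore an integer linear combination of at most $(N+1)^{2\Delta}$
rectangle indicators. The same representation is valid modulo $p$.
\end{proof}

\section{Probabilistic Rank Lower Bounds}

This section proves the result that underlies all of our lower bounds, and then
deduces Theorem~\ref{thm:ghd}.

\begin{thm}\label{thm:core}
Fix a constant $\eps>0$. Let $F\colon X\times X\to\zoo$ satisfy
$\Exp F\geq n^{-3}$, and suppose that some interval $I\subseteq\mathbb R$, bounded
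or not, has
\begin{equation}\label{eq:distort}
\bigl|\Prob[\Phi\in I\mid F=1]-\Prob[\Phi\in I]\bigr|\geq\eps .
\end{equation}
Then
\[
\log\prank_{n^{-6}}F=\Omega\left(\frac{\sqrt n}{\log^6n}\right).
\]
\end{thm}

\subsection{Biased inputs}
We first show that a function satisfying~\eqref{eq:distort} notices a small bias.
The change in its expectation is a constant fraction of $\Exp F$, however small
$\Exp F$ may be.

\begin{lem}\label{lem:tilt}
For every $\eps>0$ there is a constant $0<\eta\leq1/2$ with the following property
for all sufficiently large $n$. If $F\colon X\times X\to\zoo$ is not identically
zero and satisfies~\eqref{eq:distort} for some interval, then there is $\rho$ with
$|\rho|\leq1/\sqrt n$ and
\[
\Bigl|\Exp_{\mu_\rho}F-\Exp F\Bigr|\geq\eta\Exp F .
\]
\end{lem}

\begin{proof}
Suppose not. Then there is a sequence of functions $F$ satisfying
\eqref{eq:distort}, with $n\to\infty$, along which
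$\Exp_{\mu_\rho}F/\Exp F\to1$ uniformly in $|\rho|\leq1/\sqrt n$. Fix
$\theta\in[-1,1]$ and take $\rho=\tanh(\theta/\sqrt n)$. Then
$|\rho|\leq1/\sqrt n$, and $\mu_\rho$ has density
$e^{\theta\Phi}/\cosh^n(\theta/\sqrt n)$. Hence
\[
\Exp[e^{\theta\Phi}\mid F=1]
=\cosh^n\Bigl(\frac\theta{\sqrt n}\Bigr)\cdot\frac{\Exp_{\mu_\rho}F}{\Exp F}
\;\longrightarrow\;e^{\theta^2/2}.
\]
Convergence of moment generating functions on a neighborhood of zero implies
convergence in distribution~\cite{curtiss}. So the conditional law of $\Phi$ given
$F=1$ tends to the standard Gaussian. The unconditional law has the same limit by
the central limit theorem. Since the limit has a continuous distribution
function, both convergences are uniform over intervals. This
contradicts~\eqref{eq:distort}.
\end{proof}

Next, we convert an input of $H_N$ into a sample from $\mu_\beta$, with $\beta$ a
prescribed affine function of $W$.

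\begin{lem}\label{lem:simulate}
Let $w\in\{0,1,\dots,N\}$ and $|\lambda|\leq1/2$. Using shared randomness and no
communication, Alice can map $u\in\zoo^N$ to $x\in X$ and Bob can map
$v\in\zoo^N$ to $y\in X$ so that $(x,y)$ has distribution $\mu_\beta$, where
\[
\beta=\lambda\cdot\frac{W(u,v)-w}{N}.
\]
\end{lem}

\begin{proof}
The $n$ coordinates are generated independently. For each one, the players produce
signs $A$ and $B$ by one of three rules, selected with shared randomness.
\begin{enumerate}[label=\textup{(\alph*)}]
\item With probability $|\lambda|$, they choose $j\in\{1,\dots,N\}$ and
$r,r'\in\zoo$ uniformly, and set $A=(-1)^{u_jr}$ and $B=(-1)^{(v_j+r)r'}$.
Averaging over $r'$ cancels the case $r\neq v_j$. For fixed $j$, the mean of $AB$
is therefore $\frac12(-1)^{u_jv_j}=\frac12-u_jv_j$. Overall it is
$\frac12-\frac WN$.
\item With probability $|\lambda|$, they set $A=1$ and let $B$ be a random sign
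with mean $\frac wN-\frac12$.
\item Otherwise, they set $A=1$ and let $B$ be a uniformly random sign.
\end{enumerate}
The product $AB$ has mean $|\lambda|(w-W)/N$. Bob negates $B$ if $\lambda>0$,
which makes the mean $\beta$. Finally, the players multiply $A$ and $B$ by a shared
uniformly random sign to obtain $x_i$ and $y_i$.
\end{proof}

\subsection{Locating the inner product}
We know the behavior of $F$ at only two biases, $0$ and $\rho$. This is enough to
decide between any two well-separated candidate values of $W$, provided that one
of them is correct. The proof below runs all such comparisons.

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Put $\alpha=\Exp F$ and $R=\prank_{n^{-6}}F$. Let $\eta$ and $\rho$ be given by
Lemma~\ref{lem:tilt}. Define
\[
N=\left\lfloor\frac n{(10\log n)^2}\right\rfloor,\qquad
\Delta=\left\lceil\frac{2N}{\sqrt n}\right\rceil,\qquad
M=\max\left\{1,\left\lfloor\frac1{2\alpha}\right\rfloor\right\}\leq n^3 .
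\]
The matrices $P_w$ of Proposition~\ref{prop:window} then satisfy
\begin{equation}\label{eq:window-rank}
\log\rank P_w\leq\left(\frac{4N}{\sqrt n}+2\right)\log n
\leq\frac25\sqrt N+2\log n\leq\frac12\sqrt N .
\end{equation}

\medskip\noindent\textit{Step 1: Amplification.}
Let $h(\beta)=(1-\Exp_{\mu_\beta}F)^M$. This is the probability that $F$ vanishes
on $M$ independent samples from $\mu_\beta$. We claim that
\begin{equation}\label{eq:gap}
|h(\rho)-h(0)|\geq\eta/16 .
\end{equation}
If $M=1$, then $\alpha>1/4$ and the difference is at least $\eta\alpha$. If
$M\geq2$, then $\alpha\leq1/4$ and $1/4\leq M\alpha\leq1/2$. The function
$\phi(t)=(1-\alpha t)^M$ is decreasing on $[0,1/\alpha]$, and for
$0\leq t\leq3/2$ we have
\[
|\phi'(t)|=M\alpha(1-\alpha t)^{M-1}\geq\tfrac14(1-M\alpha t)\geq\tfrac1{16}.
\]
Now $h(0)=\phi(1)$ and $h(\rho)=\phi(t)$ for some $t$ with $|t-1|\geq\eta$. Since
$\eta\leq1/2$, this proves~\eqref{eq:gap}.

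\medskip\noindent\textit{Step 2: Comparing candidates.}
Let $u,v\in\zoo^N$ be given, and write $W=W(u,v)$. For each ordered pair
$w,w'\in\{0,\dots,N\}$ with $|w-w'|>\Delta$, we define a test $T_{w,w'}$. Set
$\lambda=\rho N/(w'-w)$, so that $|\lambda|\leq1/2$. By
Lemma~\ref{lem:simulate}, the players can sample from $\mu_\beta$ with
\[
\beta=\rho\cdot\frac{W-w}{w'-w}.
\]
The test draws $\ell$ groups of $M$ samples each, all independent. It accepts if
the fraction of groups on which $F$ vanishes identically differs from $h(0)$ by
less than $\eta/32$.

If $W=w$ then $\beta=0$, and if $W=w'$ then $\beta=\rho$. By~\eqref{eq:gap} and
Hoeffding's inequality, we can choose $\ell=O(\log n)$ so that the test accepts
when $W=w$ and rejects when $W=w'$, in each case with error at most $n^{-2}$. We
make no claim about other values of $W$.

Say that $w$ \emph{survives} if all the tests $T_{w,w'}$ accept. At most $2(N+1)$
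tests have $W$ as one of their two indices, and with probability $1-o(1)$ all of
them behave as described. In that event $W$ survives, whereas every $w$ with
$|w-W|>\Delta$ is eliminated by $T_{w,W}$. Let $E_w(u,v)\in\zoo$ indicate that $w$
is the least survivor. By Proposition~\ref{prop:window}, the identity
\begin{equation}\label{eq:decomposition}
H_N=\sum_{w=0}^{N}E_w\circ P_w
\end{equation}
holds at each entry with probability $1-o(1)$, uniformly over the entries.

\medskip\noindent\textit{Step 3: Rank.}
Fix the shared randomness. The tests evaluate $F$ on $Q\leq(N+1)^2\ell M$ samples.
In each sample, $x$ depends only on $u$ and $y$ depends only on $v$. As a matrix
indexed by $(u,v)$, each evaluation is thus obtained by selecting rows and columns
of $F$. Its $n^{-6}$-error probabilistic rank is at most $R$.

Each $E_w$ is computed from these $Q$ matrices by a circuit of depth $5$ and size
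$n^{O(1)}$. One layer computes the OR of each group. Two layers evaluate each test
as a DNF formula in $\ell=O(\log n)$ bits. One layer determines the survivors, and
one checks that $w$ is the least of them. Proposition~\ref{prop:circuit} gives a
random matrix $L_w$ with
\[
\log\rank L_w=O(\log(nR)\log^5n)
\]
that differs from $E_w$ at each entry with probability at most $Qn^{-6}+n^{-2}$.
Since $(N+1)^3\ell=o(n^3)$ and $M\leq n^3$, we have
$(N+1)(Qn^{-6}+n^{-2})=o(1)$.

Combining this with~\eqref{eq:decomposition}, we see that the random matrix
$L=\sum_wL_w\circ P_w$ differs from $H_N$ at each entry with probability $o(1)$.
Some realization of $L$ therefore differs from $H_N$ in $o(4^N)$ entries. By
Theorem~\ref{thm:rigidity} and~\eqref{eq:window-rank},
\[
\sqrt N<\log\rank L\leq\log(N+1)+\tfrac12\sqrt N+O(\log(nR)\log^5n).
\]
Hence $\log R=\Omega(\sqrt N/\log^5n)=\Omega(\sqrt n/\log^6n)$.
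\end{proof}

Theorem~\ref{thm:core} and Corollary~\ref{cor:outputs} immediately give the form
of the result that we will use.

\begin{cor}\label{cor:core}
Let $F$ satisfy the hypotheses of Theorem~\ref{thm:core}. If $F$ is a function of
at most $4\log n$ outputs of a rectangle circuit of depth $d$ and size at most
$2^c$, then
\[
c=\Omega\left(\left(\frac{\sqrt n}{\log^8n}\right)^{1/d}\right).
\]
\end{cor}

\subsection{Gap Hamming distance}
We begin with the upper bound, stated with a general error parameter because
Section~\ref{sec:bell} needs it as well. The construction follows~\cite{ow,amano}.

\begin{prop}\label{prop:upper}
Fix real numbers $a<b$ and an integer $d\geq1$. For $n^{-4}\leq\delta\leq1/3$,
there is a depth-$d$ protocol of cost $O((\sqrt n\log(1/\delta))^{1/d})$ that
accepts with probability at most $\delta$ when $\Phi\leq a$, and at least
$1-\delta$ when $\Phi\geq b$. For $d=1$, it is an Arthur--Merlin protocol.
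\end{prop}

\begin{proof}
Call a random circuit an \emph{$(\alpha,\lambda)$-separator} if it accepts every
input in one of the classes $\{\Phi\leq a\}$, $\{\Phi\geq b\}$ with probability at
most $\alpha$, and every input in the other with probability at least
$e^\lambda\alpha$. We refer to these as its \emph{low} and \emph{high} class. Put
\[
\kappa=\frac{b-a}2,\qquad
t=\left\lceil\Bigl(\frac{4\sqrt n}{\kappa}\ln\frac1\delta\Bigr)^{1/d}\right\rceil .
\]

Choose coordinates $i_1,\dots,i_t$ and signs $\sigma_1,\dots,\sigma_t$ uniformly
and independently. The condition that $x_{i_j}=y_{i_j}=\sigma_j$ for all $j$
defines a random rectangle. It contains $(x,y)$ with probability
$4^{-t}(1+\Phi/\sqrt n)^t$. This rectangle is an $(\alpha_0,\lambda_0)$-separator
with high class $\{\Phi\geq b\}$, where
\[
\alpha_0=4^{-t}(1+a/\sqrt n)^t\in[8^{-t},2^{-t}],\qquad \lambda_0=\kappa t/\sqrt n .
\]

Given an $(\alpha,\lambda)$-separator with $\alpha\leq1/2$, consider the negated OR
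of $K=\lceil t/\alpha\rceil$ independent copies. It accepts inputs of the low class
with probability at least $\beta=(1-\alpha)^K$, and
$e^{-2t-1}\leq\beta\leq e^{-t}$. It accepts inputs of the high class with
probability at most
\[
(1-e^\lambda\alpha)^K\leq\beta\exp\bigl(-K\alpha(e^\lambda-1)\bigr)\leq\beta e^{-t\lambda}.
\]
It is thus a $(\beta e^{-t\lambda},t\lambda)$-separator, with the two classes
exchanged.

Apply this step $d-1$ times. We obtain $(\alpha_j,\lambda_j)$-separators with
$\lambda_j=\kappa t^{j+1}/\sqrt n$ for $j\leq d-1$. Each $\lambda_j$ is
$O(\log n)=O(t)$, so that $e^{-O(t)}\leq\alpha_j\leq2^{-t}$. The last separator has
parameters $\lambda\geq4\ln(1/\delta)$ and $\alpha\leq e^{-\lambda}$. Take the OR of
$\lceil e^{-\lambda/2}/\alpha\rceil$ independent copies of it. This circuit accepts
inputs of the low class with probability at most
$e^{-\lambda/2}+e^{-\lambda}\leq\delta$. It rejects inputs of the high class with
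probability at most $\exp(-e^{\lambda/2})\leq\delta$. Negate the output if $d$ is
even. There are $d$ layers of gates, each of fan-in $e^{O(t)}$, so the cost is
$O(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ghd}]
The upper bound is Proposition~\ref{prop:upper} with $a=-1$, $b=1$, and
$\delta=1/3$. For the lower bound, note that
$\Prob[\Phi\geq1]=\Prob[\Phi\leq-1]\geq0.15$ by the central limit theorem. By
averaging, a protocol with error $1/3$ has in its support a circuit $F$ with
\[
\Prob[F=1,\ \Phi\geq1]-\Prob[F=1,\ \Phi\leq-1]\geq0.05 .
\]
Then $\Exp F\geq0.05$, and~\eqref{eq:distort} holds with $\eps=0.025$ for one of
the intervals $[1,\infty)$ and $(-\infty,-1]$. Corollary~\ref{cor:core} completes
the proof.
\end{proof}

\section{Bell Sampling Lower Bounds}\label{sec:bell}

We now prove Theorems~\ref{thm:search} and~\ref{thm:sampling}. Throughout,
$n=2^m$. For $\tau=(a,s)$, define $y^\tau\in X$ by
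$y^\tau_i=(-1)^{\langle s,i\rangle}y_{i+a}$. Then
$\Phi_\tau(x,y)=\Phi(x,y^\tau)$, and $y\mapsto y^\tau$ is a permutation of $X$. In
particular, each $\Phi_\tau$ has the same distribution as $\Phi$.

\subsection{The quantum protocol}
Alice and Bob send the states $n^{-1/2}\sum_ix_i|i\rangle$ and
$n^{-1/2}\sum_iy_i|i\rangle$. The referee measures in the orthonormal basis
\[
\frac1{\sqrt n}\sum_i(-1)^{\langle s,i\rangle}|i\rangle|i+a\rangle,
\qquad (a,s)\in\F_2^m\times\F_2^m .
\]
The outcome $\tau$ has amplitude $\Phi_\tau(x,y)/n$, so it is distributed according
to $B_{x,y}$. In particular,
\begin{equation}\label{eq:parseval}
\sum_\tau\Phi_\tau(x,y)^2=n^2 .
\end{equation}
There are $n^2$ outcomes, and each one with $|\Phi_\tau|<1/2$ has probability less
than $1/(4n^2)$. Therefore, for every $x$ and $y$,
\begin{equation}\label{eq:heavy}
\Prob_{\tau\sim B_{x,y}}\bigl[|\Phi_\tau(x,y)|\geq1/2\bigr]\geq3/4 .
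\end{equation}

\subsection{Classical protocols}
The next proposition shows that a small circuit cannot influence the distribution
of $\Phi_\tau$ through its choice of $\tau$. This remains true if the circuit may
decline to answer, which we denote by $\bot$.

\begin{prop}\label{prop:select}
Fix $d\geq1$ and $\eps>0$. Let
$\sigma\colon X\times X\to(\F_2^m\times\F_2^m)\cup\{\bot\}$ be a function of at most
$4\log n$ outputs of a rectangle circuit of depth $d$ and size at most $2^c$.
Suppose that for some interval $I$,
\[
\bigl|\Prob[\sigma\neq\bot,\ \Phi_\sigma\in I]-\Prob[\sigma\neq\bot]\,\Prob[\Phi\in I]\bigr|\geq\eps .
\]
Then $c=\Omega((\sqrt n/\log^8n)^{1/d})$.
\end{prop}

\begin{proof}
For each of the $n^2$ outcomes $\tau$, put
\[
\alpha_\tau=\Prob[\sigma=\tau],\qquad
e_\tau=\Prob[\sigma=\tau,\ \Phi_\tau\in I]-\alpha_\tau\Prob[\Phi\in I].
\]
By hypothesis,
\[
\sum_\tau|e_\tau|\geq\eps\geq\frac\eps2\sum_\tau(\alpha_\tau+n^{-2}).
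\]
So some $\tau$ has $|e_\tau|\geq\frac\eps2(\alpha_\tau+n^{-2})$. Since
$|e_\tau|\leq\alpha_\tau$, this forces $\alpha_\tau\geq\eps/(2n^2)\geq n^{-3}$.

Define $F$ by letting $F(x,y^\tau)=1$ if and only if $\sigma(x,y)=\tau$. Then
$\Exp F=\alpha_\tau$, and
\[
\bigl|\Prob[\Phi\in I\mid F=1]-\Prob[\Phi\in I]\bigr|=\frac{|e_\tau|}{\alpha_\tau}\geq\frac\eps2 .
\]
Permuting Bob's inputs maps rectangles to rectangles, so
Corollary~\ref{cor:core} applies to $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
(i) Run the quantum protocol independently on each of the $k$ pairs. By
\eqref{eq:heavy} and Hoeffding's inequality, the error is at most
$\exp(-2(0.05)^2k)=e^{-k/200}$.

(ii) Put $\xi=\eps/800$. Consider a rectangle circuit of depth $d$ with outputs
$\tau_1,\dots,\tau_k$, whose cost is below the bound that
Proposition~\ref{prop:select} gives for the constant $\xi$. We will show that it
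succeeds with probability less than $\eps$. This suffices, because a protocol is a
distribution on circuits.

Let $Z_j\in\zoo$ indicate that $|\Phi_{\tau_j}(x^j,y^j)|\geq1/2$. Let
$q=\Prob[|\Phi|\geq1/2]$. By the central limit theorem $q\to0.617\ldots$, so
$q\leq0.62$. Take $i\neq j$, and fix all the input pairs except $(x^j,y^j)$. What
remains is a rectangle circuit on $X\times X$, and $Z_i$ is now a function of the
output $\tau_i$ alone. We apply Proposition~\ref{prop:select} twice, with
$I=(-1/2,1/2)$. The first time, $\sigma=\tau_j$. The second time, $\sigma=\tau_j$
if $Z_i=1$ and $\sigma=\bot$ otherwise. In both cases $\sigma$ is a function of the
$4\log n$ bits of $\tau_i$ and $\tau_j$. Averaging over the fixed pairs gives
\[
|\Exp[Z_j-q]|\leq\xi,\qquad |\Exp[Z_i(Z_j-q)]|\leq\xi .
\]
Hence $\Exp[(Z_i-q)(Z_j-q)]\leq2\xi$ for all $i\neq j$, and
\[
\Exp\Bigl[\Bigl(\frac1k\sum_{j=1}^kZ_j-q\Bigr)^2\Bigr]\leq\frac1k+2\xi\leq\frac\eps{200}.
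\]
Success requires $\frac1k\sum_jZ_j-q\geq0.08$. By Markov's inequality, this has
probability at most $\eps/(200\cdot0.08^2)<\eps$.

(iii) For each $j$, each $\tau$, and each choice of sign, apply
Proposition~\ref{prop:upper} to $\pm\Phi_\tau(x^j,y^j)$ with $a=1/2$, $b=1$, and
$\delta=n^{-4}$. With probability at least $1-2k/n^2=1-o(1)$, none of these $2kn^2$
tests errs. Then for each $j$ some test accepts, because~\eqref{eq:parseval}
provides a $\tau$ with $|\Phi_\tau|\geq1$. Moreover, every accepting test has
$|\Phi_\tau|>1/2$. For each $j$, output the $\tau$ of the first accepting test. One
additional layer of AND gates identifies that test, and one layer of OR gates
produces the bits of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Let $S_{x,y}=\{\tau:|\Phi_\tau(x,y)|>1\}$. Since each $\Phi_\tau$ is distributed as
$\Phi$,
\[
\Exp B_{x,y}(S_{x,y})=\Exp\bigl[\Phi^2\cdot\mathbf 1[|\Phi|>1]\bigr].
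\]
Suppose that the protocol has cost below the bound of
Proposition~\ref{prop:select} for the constant $\eps/2$. Taking $I=[-1,1]$, we see
that its output lies in $S_{x,y}$ with probability at most
$\Prob[|\Phi|>1]+\eps/2$. Its average statistical distance from $B_{x,y}$ is
therefore at least
\[
\Exp\max\{\Phi^2-1,0\}-\eps/2 .
\]
The central limit theorem and the bound $\Exp\Phi^4\leq3$ give
\[
\Exp\max\{\Phi^2-1,0\}\;\longrightarrow\;
2\int_1^\infty(z^2-1)\frac{e^{-z^2/2}}{\sqrt{2\pi}}\,dz=\sqrt{\frac2{\pi e}} .
\]
So the average distance exceeds $\sqrt{2/(\pi e)}-\eps$ for large $n$.
\end{proof}

\noindent
The average distance of the uniform distribution from $B_{x,y}$ is exactly
$\Exp\max\{\Phi^2-1,0\}$. This justifies the optimality claim made in the
introduction.

\subsection{An algebraic oracle}
Let $A$ be an oracle, that is, a Boolean function on $\zoo^\ell$ for each length
$\ell$. Following Aaronson and Wigderson~\cite{aw}, we write $\tilde A$ for the
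oracle that evaluates the multilinear extensions of these functions over every
finite field. We use their method of transferring communication lower bounds to
this setting.

\begin{cor}\label{cor:oracle}
There are an oracle $A$ and a search problem with the following two properties. A
polynomial-time quantum algorithm with oracle $A$ solves the problem with
probability $1-o(1)$. Every polynomial-time randomized algorithm with an oracle in
$\PH^{\tilde A}$ succeeds with probability at most $1/2$ on infinitely many inputs.
\end{cor}

\begin{proof}
At length $2m+1$, the oracle encodes an input of $\HB_{2^m,m}$ by
\[
x^j_i=(-1)^{A(0,j,i)},\qquad y^j_i=(-1)^{A(1,j,i)},
\]
where $i\in\zoo^m$ and $j$ ranges over the first $m$ strings in $\zoo^m$. All other
values of $A$ are zero. The problem, on input $1^m$, is to produce a valid output
for this instance. The states and the measurement of the quantum protocol can be
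implemented in time polynomial in $m$, with error $e^{-m/200}$ for every $A$.

Fix a randomized algorithm and the alternating polynomial-time machine that defines
its oracle. Fix $A$ at all lengths other than $2m+1$. At that length,
\[
\tilde A(z_0,z)=(1-z_0)\tilde A(0,z)+z_0\tilde A(1,z),
\]
and Alice and Bob can each compute one of the two terms. A deterministic
polynomial-time computation with oracle $\tilde A$ is therefore simulated with
$m^{O(1)}$ bits of communication, and so accepts a union of $2^{m^{O(1)}}$
rectangles. Each quantifier of the alternating machine adds one layer of gates. The
randomized algorithm adds two more: an OR over the sequences of oracle answers that
lead to a given output bit, and an AND that checks those answers. We obtain a
protocol of constant depth and cost $m^{O(1)}$. By Theorem~\ref{thm:search}(ii),
for all large $m$ there is an input of $\HB_{2^m,m}$ on which it succeeds with
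probability at most $1/2$.

List all pairs of an algorithm and a machine, each infinitely often, and construct
$A$ in stages. At each stage, choose $m$ large enough that length $2m+1$ has not
been frozen and the previous paragraph applies, with $A$ equal to zero at all other
unfrozen lengths. Place a bad input at length $2m+1$. Then freeze that length and
every length that the pair can query on input $1^m$.
\end{proof}

\section{Open Problems}

The main remaining question is whether some promise \emph{decision} problem with an
efficient quantum protocol lies outside $\PHcc$. Our argument relies on the
protocol naming a particular outcome, so that a rare event can be amplified. In
query complexity, the step from search to decision required second-level Fourier
estimates~\cite{rt}, and we do not know their analogue for rectangle circuits.

It would also be interesting to prove a polynomial Arthur--Merlin lower bound for
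set disjointness. That function has low probabilistic rank, so
Theorem~\ref{thm:core} cannot apply. Finally, one can ask whether the logarithmic
factors in Theorem~\ref{thm:ghd} can be removed, and whether
Theorem~\ref{thm:core} remains true for $\eps=n^{-\Omega(1)}$ with a polynomial
lower bound.

\end{document}
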